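\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theo}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title{The stable junctions of mean curvature flow in all space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine in every dimension which junctions of a surface cluster are stable under mean curvature flow. They are the cones associated with regular simplices. Every other stationary cone is destroyed by an arbitrarily small perturbation. This includes area minimizing cones such as the cone over the hypercube, and for these the junction disappears instantly. No regularity of the cone is assumed. We also show that stable self-shrinking clusters obey Plateau's laws and a sharp curvature inequality, and in $\R^3$ we bound the topology of their vanishing grains.
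\end{abstract}
\noindent{\bf Key words:} Mean curvature flow, surface clusters, Plateau's laws, generic singularities, entropy.

\noindent{\bf AMS-Classification:} 53E10, 49Q20, 35K93, 35R35.

\section{Introduction}\label{sec:intro}

The interfaces of a partition of $\R^{n+1}$ move by mean curvature if
$$V=H$$
on every sheet and the surface tensions balance where sheets meet. We take all surface tensions and mobilities equal to one. To pose this problem in a classical sense one has to know which junctions to allow.

For curves in the plane one allows triple junctions with $120$ degree angles, see Bronsard and Reitich \cite{BR}. Local existence for hypersurfaces with triple junctions was proved by Freire \cite{F} for graphs in $\R^3$ and by Depner, Garcke and Kohsaka \cite{DGK} in general, see also Schulze and White \cite{SW}. In \cite{DGK} different triple junctions must not meet, although, as the authors point out, they do meet in soap bubble clusters. Weak solutions with arbitrary junctions were constructed by Kim and Tonegawa \cite{KT}. Regularity of Brakke flows near a triple junction is studied by Stuvard and Tonegawa \cite{ST}.

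One might expect that the junctions of the flow are those of soap films. In $\R^3$ these are the triple junction and the tetrahedral point, by Taylor's theorem \cite{T}. Both belong to the following family. Let $1\le k\le n+1$ and let $w_0,\dots,w_k\in\R^{n+1}$ satisfy $\sum_iw_i=0$ and $|w_i-w_j|=1$ for $i\neq j$. The partition into the cells
\begin{equation}\label{simplex}
C_i=\{y \mid w_i\cdot y>w_j\cdot y\ \mbox{ for all } j\ne i\}
\end{equation}
is called a \emph{simplex cone}. Simplex cones minimize area, see Lawlor and Morgan \cite{LM}. From $\R^4$ on there are other minimizers, for instance Brakke's cones over hypercubes \cite{B} and, in $\R^8$, the Simons cone. No classification of minimizing cones is available in general dimension. We show that the dynamical question nevertheless has a complete answer.

\bigskip\noindent
\textbf{Main result.}\\
\textit{Let $\C$ be a stationary conical partition of $\R^{n+1}$ with density $\Theta$.
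\begin{itemize}
\item[-] If $\C$ is a simplex cone, then every multiphase Brakke flow whose cells stay at bounded distance from those of $\C$ has, at each positive time, a point of Gaussian density at least $\Theta$.
\item[-] If $\C$ is not a simplex cone and $\eps>0$, then there are arbitrarily small perturbations of $\C$ such that every Brakke flow starting from them has Gaussian density less than $\Theta$ at all points and all times $\tau\ge\eps$. If $\C$ minimizes area, then the perturbation can be chosen of class $C^{1,1}$ with tangent cone $\C$ at the vertex, and the conclusion holds for all $\tau>0$.
\end{itemize}}

\medskip
The precise statement is Theorem \ref{thm:cones}. In particular, there are $C^{1,1}$ clusters in $\R^4$ with a hypercube vertex from which no solution keeps this vertex for any positive time, although the hypercube cone minimizes area.

Colding and Minicozzi \cite{CM} classified the smooth singularity models which cannot be perturbed away, and Zhu \cite{Z} extended this to hypersurfaces with small singular sets, including minimal cones. Their proofs use that the first eigenfunction of the Jacobi operator has a sign. At a triple junction the three normal velocities add up to zero, so this tool is lost. The closest result with junctions that we know of is due to Chang \cite{C} and concerns shrinking networks in the plane.

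We also consider singularity models which are not cones. Here we fall short of a classification. We prove that a stable self-shrinking partition satisfies Plateau's laws and that the Gaussian mean of its squared second fundamental form is at most one, which is the value for the round sphere (Theorem \ref{thm:shrinkers}). In $\R^3$ we bound the number and the complexity of its grains in any given ball, apart from tori without vertices (Theorem \ref{thm:grains}).

The proof of the main result runs as follows. A cone which does not minimize area is destroyed by a local modification. A minimizing cone consists of smooth sheets and triple junctions up to a set of zero capacity. We inflate one cell at a time and add up the second variations, whereupon the junction terms cancel. This device, and its use together with translations to prove flatness, is taken from the work of Milman and Neeman \cite{MN} on Gaussian multi-bubbles; see Wang \cite{W} for a related Bernstein theorem. Applied to the link of the cone, it gives an unstable direction orthogonal to the translations, unless all sheets are flat and every inflation is a translation. In that case a convex potential shows that the cone is a simplex cone. Finally we multiply the unstable direction by a radial profile which lowers the Gaussian area on all scales at once. The persistence of simplex junctions follows from a degree argument and the multi-bubble theorem of \cite{MN}.

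\section{Variational formulation}\label{sec:form}

\subsection{Partitions and Gaussian area}

A \emph{partition} $\E=(E_1,\dots,E_q)$ of $\R^{n+1}$ is a family of sets of locally finite perimeter which are disjoint and cover $\R^{n+1}$ up to null sets. Its area measure is $\mu=\mu_\E=\frac12\sum_i|D1_{E_i}|$, which we assume to be nonzero, and its interface is $\G=\operatorname{spt}\mu$. We write $N$ for a unit normal, $X^\perp=(X\cdot N)N$ and $X^\top=X-X^\perp$. For $x\in\R^{n+1}$ and $t>0$ put
$$
\rho_{x,t}(y)=(2\pi t)^{-n/2}e^{-|y-x|^2/(2t)},\qquad
F_{x,t}(\E)=F_{x,t}(\mu)=\int\rho_{x,t}\,d\mu .
$$
We abbreviate $\rho=\rho_{0,1}$. The inner product and the norm of $L^2(\rho\,d\mu)$ are denoted by $\la\cdot,\cdot\ra$ and $\|\cdot\|$.

All Brakke flows $(\mu_\tau)_{\tau\ge0}$ are assumed to have bounded area ratios. The only property we use is Huisken's monotonicity formula \cite{H,I}: the function $t\mapsto F_{x,t}(\mu_{\tau-t/2})$ is nondecreasing on $(0,2\tau]$. Its limit as $t\to0$ is the Gaussian density $\Theta(x,\tau)$. Hence
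\begin{equation}\label{huisken}
\Theta(x,\tau)\le F_{x,2\tau}(\mu_0).
\end{equation}

A partition is a \emph{shrinker} if $\mu$ has polynomial growth and
\begin{equation}\label{shrinker}
\int\dive_\G X\,d\mu=\int X\cdot y^\perp\,d\mu\qquad\mbox{for all } X\in C^1_c(\R^{n+1};\R^{n+1}).
\end{equation}
On smooth parts this says $H=y\cdot N$, where $H$ is the trace of the second fundamental form $\Pi=\nabla N$. The stationary cones are the shrinkers with $y^\perp=0$. The \emph{spine} of a shrinker is the space of all $e\in\R^{n+1}$ with $e^\perp=0$ almost everywhere. These are the directions in which all cells are translation invariant. A shrinker is the product of its spine and a shrinker with trivial spine, its \emph{cross-section}, and both have the same Gaussian areas.

For a shrinker, \eqref{shrinker} shows that the first variation of $F_{x,t}$ in a direction $X$ of polynomial growth is
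\begin{equation}\label{first}
\delta F_{x,t}(X)=\int X\cdot\Big(y-\frac{y-x}{t}\Big)^{\!\perp}\rho_{x,t}\,d\mu .
\end{equation}
Moreover $e\cdot\nabla_xF_{x,t}=-\delta F_{x,t}(e)$ and $\partial_tF_{x,t}=-\frac1{2t}\delta F_{x,t}(y-x)$. As in \cite{CM} we differentiate along the path $(x,t)=(\lambda e,1+a\lambda^2)$ and find
\begin{equation}\label{path}
\frac{d}{d\lambda}F_{x,t}=-\frac{\lambda}{t^2}\int|(e+a\lambda y)^\perp|^2\rho_{x,t}\,d\mu .
\end{equation}
Thus $F_{x,t}\le\Lambda:=F_{0,1}$ for all $(x,t)$, and $\mu(B_r(x))\le C\Lambda r^n$. The number $\Lambda$ is the entropy. For a cone it equals the density $\Theta$ at the vertex. If $\C$ is a stationary cone with trivial spine, then \eqref{path} with $a=0$ and scaling give, for every $\delta>0$, a constant $c(\delta)>0$ with
\begin{equation}\label{gap}
F_{x,t}(\C)\le\Theta-c(\delta)\qquad\mbox{whenever } |x|\ge\delta\sqrt t .
\end{equation}

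We call a shrinker $\E$ \emph{removable} if there are a neighbourhood $U$ of $(0,1)$ and partitions $\E^j$, equal to $\E$ outside a fixed ball, such that $\E^j\to\E$ in $L^1$, $\mu_{\E^j}\to\mu_\E$ weakly, and
$$\sup_{(x,t)\in U}F_{x,t}(\E^j)<\Lambda .$$
By \eqref{huisken}, no flow starting from $\E^j$ then reaches the density $\Lambda$ in a fixed space-time neighbourhood of the original singularity. A shrinker which is not removable is called \emph{stable}. This is a nonlinear form of the $F$-stability of \cite{CM}. As there, it should be applied to the cross-section when the shrinker is a cylinder.

\subsection{Regularity}

A partition is \emph{minimizing} if no compactly supported change of its cells lowers the area.

\begin{lemma}\label{lem:almgren}
Let $\E$ be a minimizing cone or a stable shrinker. For every $R$ there are $C,r_0>0$ with the following property. If $\phi:\R^{n+1}\to\R^{n+1}$ is Lipschitz, $W=\{\phi\ne\id\}$, and $W\cup\phi(W)$ lies in a closed ball $B\subset B_R$ of radius $r<r_0$, then
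\begin{equation}\label{almost}
\Hs^n(\G\cap W)\le(1+Cr)\,\Hs^n(\phi(\G\cap W)).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{shrinker} and the monotonicity formula for varifolds, $\mu$ has density at least one everywhere on $\G$. Hence $\mu$ is the restriction of $\Hs^n$ to $\G$. The push-forward of the current $[E_i]$ under $\phi$ is given by an integer valued $BV_{\rm loc}$ function $\theta_i$ whose derivative is concentrated on $\phi(\G)$, and $\sum_i\theta_i=1$. Assign each point to the first index with $\theta_i\ge1$. This defines a partition $\E'$ which equals $\E$ outside $B$ and whose area measure $\mu'$ is at most the restriction of $\Hs^n$ to $\phi(\G)$. For a minimizing cone \eqref{almost} follows with $C=0$.

Let $\E$ be stable. If $\mu'(B)>2\mu(B)$, then \eqref{almost} is obvious. Otherwise we claim that, for $r_0$ small, there is $(x,t)$ with $|x|\le1$, $\frac12\le t\le2$ and $F_{x,t}(\E')\ge\Lambda$. Indeed, counterexamples with $r\to0$ would show that $\E$ is removable. Since $\Lambda\ge F_{x,t}(\E)$, we get
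$$\int_{\G\cap W}\rho_{x,t}\,d\Hs^n\le\int_{\phi(\G\cap W)}\rho_{x,t}\,d\Hs^n .$$
Now use $\sup_B\rho_{x,t}\le(1+Cr)\inf_B\rho_{x,t}$.
\end{proof}

We use the following regularity theorem. It is due to Almgren \cite{A} and Taylor \cite{T} for $n=2$. For general $n$ it was announced by White and proved by Colombo, Edelen and Spolaor \cite{CES}, building on work of Simon and of Naber and Valtorta. Smoothness up to the triple junction goes back to Kinderlehrer, Nirenberg and Spruck \cite{KNS}. The Gaussian setting is discussed in \cite{MN}.

\begin{theo}\label{thm:reg}
The interface of a shrinker which satisfies \eqref{almost} is the disjoint union of
\begin{itemize}
\item[-] a smooth hypersurface, whose components we call faces;
\item[-] a smooth $(n-1)$-manifold $\Sigma$, along which three faces, smooth up to $\Sigma$, meet at $120$ degrees;
\item[-] an $(n-2)$-manifold $\Sigma_T$, near which $\G$ is $C^{1,\alpha}$-diffeomorphic to its tangent cone, a simplex cone with $k=3$;
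\item[-] a closed set $\Sigma_*$ of locally finite $\Hs^{n-3}$-measure, empty for $n\le2$.
\end{itemize}
\end{theo}

We call such a shrinker \emph{regular} and put $\mathcal B=\Sigma_T\cup\Sigma_*$, which is a closed set. A connected component $\Omega$ of $\R^{n+1}\setminus\G$ is called a \emph{grain}. The two sides of a face belong to different cells and hence to different grains.

\begin{lemma}\label{lem:cutoff}
For a regular shrinker there are $\eta_j\in C_c^\infty(\R^{n+1}\setminus\mathcal B)$ with $0\le\eta_j\le1$, $\eta_j\to1$ $\mu$-almost everywhere and $\|\nabla\eta_j\|\to0$. For a regular cone with $n\ge3$ the same holds on the link $L=\G\cap S^n$, with respect to $\Hs^{n-1}$.
\end{lemma}

\begin{proof}
Let $m=n$ in the first case and $m=n-1$ in the second. In both cases balls of radius $r$ have measure at most $Cr^m$. In the first case the Gaussian weight allows us to cut off outside a large ball. The relevant part of $\Sigma_*$ is then compact and $\Hs^{m-2}$-null; for the link this holds because $\Sigma_*$ is a cone with $\Hs^{n-2}(\Sigma_*)=0$. Cover it by finitely many small balls with $\sum r_l^{m-2}<\eps$. The minimum of the usual cutoff functions of these balls has energy at most $C\eps$. Outside the balls there remains a compact part of an $(m-2)$-dimensional $C^1$ manifold. Its $r$-neighbourhood has measure $O(r^2)$, so a logarithmic cutoff in the distance to it has arbitrarily small energy. Multiply the cutoffs and mollify.
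\end{proof}

\section{Linearization}\label{sec:lin}

Let $\E$ be a regular shrinker. We write
$$Q(X,Y)=\partial_s\partial_\sigma F_{0,1}\big((\id+sX+\sigma Y)(\E)\big)\big|_{s=\sigma=0},\qquad Q(X)=Q(X,X).$$
If $X$ is smooth with compact support disjoint from $\mathcal B$, and $f=X\cdot N$, then the second variation formula for clusters reads, see e.g. \cite{MN},
\begin{equation}\label{second}
Q(X)=\sum_{\mbox{\scriptsize faces }M}\Big\{\int_M\big(|\nabla f|^2-(|\Pi|^2+1)f^2\big)\rho-\int_{\partial M}f\,(X\cdot\nu)\,\Pi(\nu,\nu)\,\rho\Big\}.
\end{equation}
Here $\nu$ is the outer conormal, and we omit the Hausdorff measures. The right side depends only on $X^\perp$, since the three normals span the normal plane of $\Sigma$. The polarized formula holds as soon as one of the two fields is supported away from $\mathcal B$. We need three kinds of variations.

\medskip
\noindent{\bf Change of centre and scale:}
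Let $G(s,x,t)=F_{x,t}((\id+sX)(\E))$. By \eqref{first}, the point $(0,0,1)$ is critical for $G$. Computing the mixed derivative in $x$ and $t$ in both orders gives $\la e^\perp,y^\perp\ra=\frac12\la e^\perp,y^\perp\ra$, so $e^\perp$ and $y^\perp$ are orthogonal. Differentiating \eqref{first} further, we find that the Hessian of $G$ in the direction $(s,e,a)$ is
\begin{equation}\label{hessian}
s^2Q(X)+2s\la X^\perp,e^\perp+ay^\perp\ra-\|e^\perp\|^2-\tfrac12a^2\|y^\perp\|^2 .
\end{equation}
Moving the centre by $e$ is the same as moving the partition by $-e$. Hence
\begin{equation}\label{mixed}
Q(X,e)=-\la X^\perp,e^\perp\ra .
\end{equation}

\medskip
\noindent{\bf Modulated translations:}
Let $g$ be a $C^1$ function such that $g$ and $\nabla g$ are bounded, and let $e\in\R^{n+1}$. Then, with no condition on the support,
\begin{equation}\label{modulated}
Q(ge)=\int\big(|\nabla_\G g|^2-g^2\big)|e^\perp|^2\rho\,d\mu .
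\end{equation}
Indeed, the tangential Jacobian of $\id+sge$ is $1+s\,e\cdot\nabla_\G g+\frac12s^2|\nabla_\G g|^2|e^\perp|^2+O(s^3)$. Therefore
$$Q(ge)=\int\Big(|\nabla_\G g|^2|e^\perp|^2+g^2\big((y\cdot e)^2-|e|^2\big)-2g\,(y\cdot e)\,e\cdot\nabla_\G g\Big)\rho\,d\mu .$$
We obtain \eqref{modulated} by adding
$$0=\delta F_{0,1}\big(g^2(y\cdot e)e\big)=\int\Big(2g\,(y\cdot e)\,e\cdot\nabla_\G g+g^2|e^\top|^2-g^2(y\cdot e)^2\Big)\rho\,d\mu .$$

\medskip
\noindent{\bf Inflation of one grain:}
For a grain $\Omega$ let $n_\Omega$ be the outer unit normal on the faces of $\Omega$, and zero on all other faces. Then
\begin{equation}\label{twice}
D1_\Omega=-n_\Omega\,\mu,\qquad\sum_\Omega|n_\Omega|^2=2 .
\end{equation}
There is a smooth field $X_\Omega$ on $\R^{n+1}\setminus\mathcal B$ with $X_\Omega^\perp=n_\Omega$. By a partition of unity it suffices to construct it near a point of $\Sigma\cap\partial\Omega$. Let $M_1,M_2$ be the faces of $\Omega$ there, extend their outer normals $N_1,N_2$ smoothly, and let $N_1^*,N_2^*$ be the dual basis of their span. The field $N_1^*+N_2^*$ has the correct normal part on $M_1$ and $M_2$. Its normal part on the third face $M_3$ vanishes along $\Sigma$. Let $d_1$ be the signed distance to a smooth extension of $M_1$. On $M_3$ the function $d_1$ has a simple zero along $\Sigma$, and $N_1^*$ is transversal to $M_3$. So the error on $M_3$ is removed by adding $b\,d_1N_1^*$ with a suitable smooth $b$, and this changes nothing on $M_1$ and $M_2$.

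Along $\Sigma$ we have $X_\Omega\cdot\nu=1/\sqrt3$ on both faces of $\Omega$. For $\varphi\in C_c^\infty(\R^{n+1}\setminus\mathcal B)$ formula \eqref{second} thus becomes
\begin{equation}\label{cell}
Q(\varphi X_\Omega)=\sum_{M\subset\partial\Omega}\Big\{\int_M\big(|\nabla_\G\varphi|^2-(|\Pi|^2+1)\varphi^2\big)\rho-\frac1{\sqrt3}\int_{\partial M}\Pi(\nu,\nu)\varphi^2\rho\Big\},
\end{equation}
where $\Pi$ is taken with respect to $n_\Omega$. Only finitely many grains meet the support of $\varphi$. If we sum over them, each face occurs twice with opposite normals, and the boundary integrals cancel:
\begin{equation}\label{trace}
\sum_\Omega Q(\varphi X_\Omega)=2\int\big(|\nabla_\G\varphi|^2-(|\Pi|^2+1)\varphi^2\big)\rho\,d\mu .
\end{equation}

\section{Analysis of the linearized problem}\label{sec:ana}

We begin with the characterization of simplex cones on which everything rests.

\begin{lemma}\label{lem:rigid}
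Let $\C$ be a regular cone with $\Pi=0$. Assume that for every grain $\Omega$ there is a vector $v_\Omega$ with $n_\Omega=v_\Omega^\perp$. Then $\C$ is a simplex cone.
\end{lemma}

\begin{proof}
We first show that the rows of the matrix valued measure $N\otimes N\,\mu$ are curl free. Fix indices $a,b,c$ and let $\psi\in C_c^\infty(\R^{n+1}\setminus\mathcal B)$. On each face the field $N_c(N_ae_b-N_be_a)$ is constant and tangential. Hence
$$\int N_c(N_a\partial_b\psi-N_b\partial_a\psi)\,d\mu=\sum_M\int_{\partial M}\psi\,N_c\,(N_a\nu_b-N_b\nu_a).$$
The integrands do not depend on the sign of $N$. At a point of $\Sigma$ choose the three normals by rotating the conormals through $90$ degrees in the normal plane. Then $N_a\nu_b-N_b\nu_a$ is the same for the three faces, and the three normals add up to zero. So the right side vanishes. By Lemma \ref{lem:cutoff} the left side then vanishes for all $\psi\in C_c^\infty(\R^{n+1})$.

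Consequently there is $w\in BV_{\rm loc}(\R^{n+1};\R^{n+1})$ with $Dw=N\otimes N\,\mu$. It takes a constant value $w_\Omega$ on each grain and jumps by a unit vector across each face. Put $p(y)=w(y)\cdot y$. Since $N\cdot y=0$, we have $\nabla p=w$ and $D^2p=N\otimes N\,\mu\ge0$. Thus $p$ is convex. It agrees with $w_\Omega\cdot y$ on the open set $\Omega$, so $p(y)\ge w_\Omega\cdot y$ for all $y$.

By hypothesis and \eqref{twice},
$$D(v_\Omega\cdot w+1_\Omega)=(v_\Omega^\perp-n_\Omega)\mu=0 .$$
So for each $\Omega$ there is an affine function which equals $1$ at $w_\Omega$ and $0$ at $w_{\Omega'}$ for all $\Omega'\neq\Omega$. The points $w_\Omega$ are therefore affinely independent. In particular there are at most $n+2$ grains, and they are given by \eqref{simplex} with these points. By affine independence any two of the cones \eqref{simplex} share a face. Hence $|w_\Omega-w_{\Omega'}|=1$ for all $\Omega\ne\Omega'$. Subtracting the mean of the $w_\Omega$ completes the proof.
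\end{proof}

We call a bounded function $g\in C^1([0,\infty))$ a \emph{profile} if $g(0)=g'(0)=0$ and $0\le rg'\le2g$. For a function $\psi$ of $r=|y|$ put
$$I(\psi)=(2\pi)^{-n/2}\int_0^\infty\psi(r)\,r^{n-1}e^{-r^2/2}\,dr .$$

\begin{lemma}\label{lem:unstable}
Let $n\ge3$ and let $\C$ be a regular cone which is not a simplex cone. Then there are $c>0$ and a smooth $0$-homogeneous vector field $Z$ on $\R^{n+1}\setminus\{0\}$ such that for every profile $g$ and every $e\in\R^{n+1}$
$$Q(gZ)\le-c\,I(g^2/r^2),\qquad\la gZ^\perp,e^\perp\ra=0 .$$
\end{lemma}

\begin{proof}
Let $\la\cdot,\cdot\ra_L$ be the inner product of $L^2(L)$, and let $P_L$ be the orthogonal projection onto $\{e^\perp\mid e\in\R^{n+1}\}$. For a $0$-homogeneous field $Y$ vanishing near $\mathcal B\cap S^n$, with $f=Y\cdot N$, put
$$Q_L(Y)=\sum_M\Big\{\int_{M\cap S^n}\big(|\nabla f|^2-|\Pi|^2f^2\big)-\int_{\partial M\cap S^n}f\,(Y\cdot\nu)\,\Pi(\nu,\nu)\Big\}.$$
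Let $Y_1,Y_2$ be $0$-homogeneous, with $Y_1$ vanishing near $\mathcal B\cap S^n$. Let $g_1$ be a profile and let $g_2$ be a profile or a constant. In polar coordinates \eqref{second} gives
\begin{equation}\label{polar}
Q(g_1Y_1,g_2Y_2)=I(g_1'g_2'-g_1g_2)\la Y_1^\perp,Y_2^\perp\ra_L+I(g_1g_2/r^2)\,Q_L(Y_1,Y_2).
\end{equation}
Here one first cuts off $g_1$ near $0$ and $\infty$ and then passes to the limit. Taking $g_2=1$, $Y_2=e$ and comparing with \eqref{mixed}, we get $Q_L(Y_1,e)=0$.

We may take the fields $X_\Omega$ and the cutoffs $\eta_j$ on the link to be $0$-homogeneous. The cancellation which gave \eqref{trace} also gives
$$\sum_\Omega Q_L(\eta_jX_\Omega)=2\int_L\big(|\nabla_\G\eta_j|^2-|\Pi|^2\eta_j^2\big).$$
Suppose that $Q_L(\eta_jX_\Omega)\ge\|(1-P_L)\eta_jn_\Omega\|_L^2$ for all $j$ and $\Omega$. Summing over $\Omega$ and letting $j\to\infty$, Fatou's lemma yields
$$2\int_L|\Pi|^2+\sum_\Omega\|(1-P_L)n_\Omega\|_L^2\le0 .$$
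By Lemma \ref{lem:rigid}, $\C$ would be a simplex cone. Hence there is a field $Y=\eta_jX_\Omega$ with
$$c:=\|(1-P_L)Y^\perp\|_L^2-Q_L(Y)>0 .$$
Choose $e_0$ with $e_0^\perp=P_LY^\perp$ and put $Z=Y-e_0$. Then $\la gZ^\perp,e^\perp\ra=I(g)\la Z^\perp,e^\perp\ra_L=0$. From \eqref{polar}, $Q_L(Y,e_0)=0$ and \eqref{modulated} we obtain
$$Q(gZ)=I(g'^2-g^2)\,\|Z^\perp\|_L^2+I(g^2/r^2)\,Q_L(Y).$$
An integration by parts shows $I(g^2)=I\big(2gg'/r+(n-2)g^2/r^2\big)$. As $g$ is a profile and $n\ge3$,
$$I(g'^2-g^2)=I\big(g'(g'-2g/r)\big)-(n-2)I(g^2/r^2)\le-I(g^2/r^2).$$
This proves the lemma.
\end{proof}

We turn to general shrinkers. Let $P$ and $P'$ be the orthogonal projections in $L^2(\rho\,d\mu)$ onto $\{e^\perp\mid e\in\R^{n+1}\}$ and onto $\R y^\perp$. We saw that $PP'=0$.

\begin{lemma}\label{lem:stable}
Let $\E$ be a stable shrinker. Then $\E$ is regular, and every smooth $X$ with compact support disjoint from $\mathcal B$ satisfies
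\begin{equation}\label{stab}
Q(X)+\|PX^\perp\|^2+2\|P'X^\perp\|^2\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Regularity follows from Lemma \ref{lem:almgren} and Theorem \ref{thm:reg}. Let $\mathcal Z$ be the affine space of all $(x,t)$ such that $x^\perp$ and $(t-1)y^\perp$ vanish identically. By \eqref{first}, each $(0,z)$ with $z\in\mathcal Z$ near $(0,1)$ is a critical point of $G$ with value $\Lambda$. The left side of \eqref{stab} is the maximum of \eqref{hessian} over $(e,a)$ for $s=1$. If it is negative, then the Hessian of $G$ is negative definite in $s$ and the directions orthogonal to $\mathcal Z$. This holds at $z=(0,1)$ and hence at all nearby $z\in\mathcal Z$. Taylor's formula gives $G(s,x,t)\le\Lambda-cs^2$ in a neighbourhood of $(0,0,1)$, so $\E$ is removable.
\end{proof}

To control the projections we use the following consequence of the Cauchy--Schwarz inequality and \eqref{twice}. For every function $\varphi$ and every normal field $\xi$,
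\begin{equation}\label{bessel}
\sum_\Omega\la\varphi n_\Omega,\xi\ra^2\le\|\varphi\|^2\sum_\Omega\int_{\partial\Omega}|\xi|^2\rho=2\|\varphi\|^2\|\xi\|^2 .
\end{equation}

\section{Stable junctions and stable singularities}\label{sec:main}

We now state the main result precisely. In parts (ii) and (iii) we assume that the spine is trivial. In general one applies them to the cross-section and takes the product with the spine, which does not change the Gaussian areas.

\begin{theo}\label{thm:cones}
Let $\C$ be a stationary conical partition of $\R^{n+1}$ with density $\Theta$.
\begin{enumerate}
\item[(i)] Let $\C=(C_0,\dots,C_k)$ be a simplex cone and let $(\mu_\tau)_{0\le\tau\le T}$ be a Brakke flow. Assume that there are $D>0$ and partitions $\E(\tau)=(E_0(\tau),\dots,E_k(\tau))$ such that $\mu_{\E(\tau)}\le\mu_\tau$ and $E_i(\tau)$ lies in the $D$-neighbourhood of $C_i$ for all $i$ and $\tau$. Then for each $\tau\in(0,T]$ there is a point $x$ with $\Theta(x,\tau)\ge\Theta$.
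\item[(ii)] Let $\C$ be minimizing with trivial spine, and not a simplex cone. Then there is a bounded vector field $X\in C^{1,1}(\R^{n+1};\R^{n+1})$, smooth away from $0$, with $X(0)=0$ and $DX(0)=0$, such that for all small $s>0$ the partition $\E=(\id+sX)(\C)$ satisfies
$$F_{x,t}(\E)<\Theta\qquad\mbox{for all } x\in\R^{n+1},\ t>0 .$$
Every Brakke flow starting from $\mu_\E$ has $\Theta(x,\tau)<\Theta$ for all $x$ and all $\tau>0$.
\item[(iii)] Let $\C$ have trivial spine and not be minimizing. Then for every $\eps>0$ there is a partition $\E$, equal to $\C$ outside $B_\eps$, such that $F_{x,t}(\E)<\Theta$ for all $x$ and all $t\ge\eps$. Every Brakke flow starting from $\mu_\E$ has $\Theta(x,\tau)<\Theta$ for all $x$ and all $\tau\ge\eps$.
\end{enumerate}
\end{theo}

\begin{proof}
(i) The Gaussian multi-bubble theorem \cite{MN} says that, among partitions into $k+1\le n+2$ cells of prescribed Gaussian measures, a translate of the simplex cone has least Gaussian area. Let $\gamma_{x,t}$ be the Gaussian probability measure with mean $x$ and covariance $t\operatorname{Id}$. In the case of equal measures the theorem gives
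\begin{equation}\label{mn}
F_{x,t}(\E)\ge\Theta\qquad\mbox{if }\ \gamma_{x,t}(E_i)=\tfrac1{k+1}\ \mbox{ for } i=0,\dots,k .
\end{equation}
Fix $\tau$, let $0<t\le\min\{1,2\tau\}$, and let $V$ be the span of the $w_i$ in \eqref{simplex}. Consider the maps
$$v(x)=\Big(\gamma_{x,t}\big(E_i(\tau-t/2)\big)-\tfrac1{k+1}\Big)_i,\qquad\ell(x)=(w_i\cdot x)_i$$
from $V$ to the hyperplane of $\R^{k+1}$ on which the coordinates add up to zero. The map $\ell$ is a linear isomorphism. For $x\in V$ with $|x|=R$, choose $i$ and $j$ such that $w_i\cdot x$ is minimal and $w_j\cdot x$ is maximal. Then $\ell_i(x)<0$ and $\dist(x,C_i)\ge(w_j-w_i)\cdot x\ge cR$. So $v_i(x)<0$ if $R$ is large, independently of $t$. Thus the segment from $v(x)$ to $\ell(x)$ avoids $0$ for $|x|=R$. By degree theory $v$ has a zero $x_t$ with $|x_t|<R$.

By \eqref{mn} and monotonicity, $F_{x_t,t'}(\mu_{\tau-t'/2})\ge\Theta$ for $t\le t'\le2\tau$. Let $x$ be a limit point of $x_t$ as $t\to0$. Then $F_{x,t'}(\mu_{\tau-t'/2})\ge\Theta$ for all $t'\in(0,2\tau]$, and so $\Theta(x,\tau)\ge\Theta$.

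\medskip
(ii) By Lemma \ref{lem:almgren} and Theorem \ref{thm:reg}, $\C$ is regular. We have $n\ge3$, since for $n\le2$ the set $\Sigma_*$ is empty and $\C$ would be a simplex cone. Let $Z$ be the field of Lemma \ref{lem:unstable} and put
$$X=g(r)Z,\qquad g(r)=\frac{r^2}{1+r^2},\qquad\Phi=\id+sX .$$
This field has the stated regularity, and $DX$ is bounded. All constants below are independent of $s$, $x$ and $t$.

Fix $t>0$ and set $g_t(r)=g(\sqrt t\,r)/g(\sqrt t)$ and $\sigma=s\,g(\sqrt t)/\sqrt t>0$. Since $\C$ is a cone,
$$F_{\sqrt t\,x,t}(\E)=F_{x,1}\big((\id+\sigma g_tZ)(\C)\big)=\int\rho(y+\sigma g_tZ-x)\,J_\sigma\,d\mu_\C ,$$
where $J_\sigma$ is the tangential Jacobian of $\id+\sigma g_tZ$. The function $g_t$ is a profile with $g_t(1)=1$. Hence $\min\{1,r^2\}\le g_t\le\max\{1,r^2\}$, and Lemma \ref{lem:unstable} gives $Q(g_tZ)\le-c$. Since the spine is trivial, $\|x^\perp\|^2\ge c|x|^2$. By Lemma \ref{lem:unstable} the mixed term in \eqref{hessian} vanishes. So the Taylor polynomial of second order in $(\sigma,x)$ is at most $\Theta-c(\sigma^2+|x|^2)$.

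To estimate the remainder put $m=g_t/r$. Then
$$|g_tZ|/r+|D(g_tZ)|\le Cm,\qquad\sigma m\le s,\qquad m\le r+r^{-1}.$$
For $s$ small and $|x|\le1$, the third derivative of the integrand along the segment from $(0,0)$ to $(\sigma,x)$ is therefore bounded by
$$C(\sigma m+|x|)^3(1+r)^6e^{-r^2/4}\le C(s+|x|)(\sigma^2m^2+|x|^2)(1+r)^6e^{-r^2/4}.$$
As $n\ge3$, the function $r^{-2}$ is $\mu_\C$-integrable near the origin. Hence
$$F_{\sqrt t\,x,t}(\E)\le\Theta-\big(c-C(s+|x|)\big)(\sigma^2+|x|^2).$$
So there is $\delta>0$ such that $F_{x,t}(\E)<\Theta$ whenever $0<s\le\delta$ and $|x|\le\delta\sqrt t$.

Now let $|x|\ge\delta\sqrt t$ and write $x=\Phi(x')$. We have $|\Phi(y)-x|\ge(1-Cs)|y-x'|$, and the Jacobian of $\Phi$ is at most $1+Cs$. With $t'=t/(1-Cs)^2$ this gives $F_{x,t}(\E)\le(1+C's)F_{x',t'}(\C)$. Since $\Phi(0)=0$, we have $|x'|\ge\frac\delta2\sqrt{t'}$ for small $s$. By \eqref{gap},
$$F_{x,t}(\E)\le(1+C's)\big(\Theta-c(\delta/2)\big)<\Theta$$
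for small $s$. The statement on Brakke flows follows from \eqref{huisken}.

\medskip
(iii) After scaling there is a partition $\E'$, equal to $\C$ outside a compact subset of $B_1$, such that the signed measure $\mu_{\E'}-\mu_\C$ has total mass $-\beta<0$. For $y\in B_1$ and $|x|+1\le t$ we have $\rho_{x,t}(y)/\rho_{x,t}(0)=1+O((|x|+1)/t)$. So there is $c>0$ such that $|x|+1\le ct$ implies
$$F_{x,t}(\E')\le F_{x,t}(\C)-\tfrac\beta2\rho_{x,t}(0)<\Theta .$$
If $|x|+1>ct$ and $t$ is large, then $|x|\ge\sqrt t$, and \eqref{gap} gives $F_{x,t}(\E')\le\Theta-c(1)+Ct^{-n/2}<\Theta$. Hence $F_{x,t}(\E')<\Theta$ for all $x$ and all $t\ge t_0$. Take $\E=\lambda\E'$ with $\lambda\le\eps$ and $\lambda^2t_0\le\eps$, and apply \eqref{huisken}.
\end{proof}

For shrinkers which are not cones, the change of scale absorbs one unstable direction. The same summation then gives an estimate instead of flatness. Put
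$$c_n=(2\pi)^{-n/2}\int_{|y|^2<n+1}(n+1-|y|^2)\,e^{-|y|^2/2}\,dy .$$

\begin{theo}\label{thm:shrinkers}
Every stable shrinker in $\R^{n+1}$ is regular and satisfies
$$\int|\Pi|^2\rho\,d\mu\le\int\rho\,d\mu\qquad\mbox{and}\qquad\int H^2\rho\,d\mu\le\sqrt n\,c_n .$$
If $H\equiv0$, then it is a simplex cone.
\end{theo}

The round sphere gives equality in the first estimate. The second bound depends neither on the entropy nor on the number of cells. For $n=2$ it is about $3.28$, while the sphere has the value $8/e\approx2.94$.

\begin{proof}
Apply \eqref{stab} to $\eta_jX_\Omega$ and sum over $\Omega$. By \eqref{trace} and \eqref{twice} the result is
$$2\|\eta_j\Pi\|^2+\sum_\Omega\|(1-P-P')\eta_jn_\Omega\|^2\le2\|\nabla_\G\eta_j\|^2+\sum_\Omega\|P'\eta_jn_\Omega\|^2 .$$
Let $j\to\infty$. We use Fatou's lemma on the left, and \eqref{bessel} with $\varphi=1-\eta_j$ on the right. This gives
\begin{equation}\label{master}
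2\|\Pi\|^2+\sum_\Omega\|(1-P-P')n_\Omega\|^2\le\sum_\Omega\|P'n_\Omega\|^2 .
\end{equation}
If $H\equiv0$, then $P'=0$ and Lemma \ref{lem:rigid} applies. In general the right side is at most $2\Lambda$ by \eqref{bessel}, which proves the first estimate.

For the second estimate, the divergence theorem gives
$$m_\Omega:=\la n_\Omega,y^\perp\ra=\int_\Omega(n+1-|y|^2)\rho\,dy .$$
The positive and the negative part of the integrand both have integral $c_n$ over $\R^{n+1}$. So $\sum_\Omega m_\Omega^2\le2c_n^2$. Since $\|P'n_\Omega\|^2\|H\|^2=m_\Omega^2$, inequality \eqref{master} yields $\|\Pi\|\,\|H\|\le c_n$. It remains to use $H^2\le n|\Pi|^2$.
\end{proof}

For $n=2$ the boundary of a grain of a regular shrinker is a topological surface. The bounded grains are those which vanish at the singular time. For a compact component $S$ of the boundary of a grain, let $g(S)$ be its genus and $V(S)$ the number of tetrahedral points on it.

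\begin{theo}\label{thm:grains}
There is a universal constant $C$ such that every stable shrinker in $\R^3$ with entropy $\Lambda$ satisfies, for all $R\ge1$,
$$\sum_S\big(1+g(S)+V(S)\big)\le C\Lambda R^4 .$$
The sum runs over all boundary components $S\subset B_R$ of grains, except for tori without tetrahedral points.
\end{theo}

\begin{proof}
By \cite{MN}, the curvature is locally square integrable on the faces and locally integrable on $\Sigma$, also near tetrahedral points. With Lemma \ref{lem:cutoff} we can therefore use \eqref{cell}, \eqref{trace} and \eqref{stab} for functions $\varphi$ which do not vanish at these points. We may also inflate the boundary components $S$ of the grains one at a time. Each face lies in exactly two of them, so \eqref{trace} and \eqref{bessel} remain true.

Let $0\le\zeta\le1$ be smooth with support in $B_{2R}$, $\zeta=1$ on $B_R$ and $|\nabla\zeta|\le2/R$. Put $\varphi=\zeta\rho^{-1/2}$ and $a=\mu(B_{2R})\le C\Lambda R^2$. Then $\|\varphi\|^2\le a$ and $\|\nabla_\G\varphi\|^2\le9R^2a$. Let $Q_S$ be the expression \eqref{cell} restricted to the faces of $S$. Let $\xi_S$ be the restriction of $\varphi n_\Omega$ to $S$, and put $p_S=\|P\xi_S\|^2+2\|P'\xi_S\|^2$. Then $Q_S+p_S\ge0$, so $|Q_S|\le Q_S+2p_S$. By \eqref{bessel} we have $\sum_Sp_S\le10a$. Together with \eqref{trace} this gives
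\begin{equation}\label{absolute}
\sum_S|Q_S|+2\int_{\G\cap B_R}|\Pi|^2\le38R^2a .
\end{equation}

We now compute $Q_S$ for $S\subset B_R$. Let $\kappa$ be the curvature vector of $\Sigma$. The equation $H=y\cdot N$ gives $\Pi(\nu,\nu)=(y+\kappa)\cdot N$. The two faces of $S$ along an edge satisfy $N_1+N_2=\sqrt3(\nu_1+\nu_2)$. With the geodesic curvature $k_g=-\kappa\cdot\nu$, formula \eqref{cell} becomes
$$Q_S=\sum_{M\subset S}\Big\{\int_M\Big(\frac{|y^\top|^2}{4}-|\Pi|^2-1\Big)+\int_{\partial M}(k_g-y\cdot\nu)\Big\}.$$
We have $\int_{\partial M}y\cdot\nu=\int_M(2-H^2)$ and $H^2-|\Pi|^2=2K$, where $K$ is the Gauss curvature. Each corner of a face has exterior angle $\arccos\frac13$. The Gauss--Bonnet formula holds on each face: remove small balls around the corners, with radii chosen such that the integral of $|\Pi|$ over the new arcs tends to zero.

Three edges and three corners of $S$ meet at each of its $V=V(S)$ vertices. So $V$ is even, there are $3V$ corners, and $\sum_M\chi(M)=\chi(S)+V/2$. Altogether
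$$Q_S=4\pi(1-g(S))-\omega V+\int_S\Big(K+\frac{|y^\top|^2}{4}-3\Big),\qquad\omega=3\arccos\tfrac13-\pi=0.55128\ldots$$
Since $|K|\le|\Pi|^2/2$, we deduce from \eqref{absolute} that
$$\sum_{S\subset B_R}\big|4\pi(1-g(S))-\omega V(S)\big|\le45R^2a .$$
Now $4\pi-22\omega>0.43$ and $24\omega-4\pi>0.66$. Hence
$$|4\pi(1-g)-\omega V|\ge\tfrac1{60}(1+g+V)$$
for all integers $g\ge0$ and all even $V\ge0$ with $(g,V)\ne(1,0)$. This proves the theorem.
\end{proof}

\begin{remark}[Scope of Theorem \ref{thm:cones}]
The theorem decides which junctions survive perturbation. It does not say that flows from generic initial data never meet another cone. Such cones can occur at isolated times, for example when two junctions collide. We also note that the partition in part (ii) has exactly the junction $\C$ at the vertex, but elsewhere it need only satisfy the angle conditions up to an error of order $s$.
\end{remark}

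\begin{remark}[Open questions]
It remains open to list the stable shrinkers with $H\not\equiv0$, even in $\R^3$. We also do not know whether their entropy is bounded by a universal constant. Such a bound would make the estimate in Theorem \ref{thm:grains} independent of $\Lambda$.
\end{remark}

\end{document}
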